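\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Lin}{\mathcal{L}}
\newcommand{\Res}{\mathcal{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\spn}{span}

\begin{document}

\title{Classification of the Stationary States near the Kolmogorov Flow\\ in the 2d Euler Equations}
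\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine all stationary solutions of the incompressible $2d$ Euler equations on the square torus whose stream function is close to that of the Kolmogorov flow in $C^r$, for any $r>3$. This solves a problem posed by Coti Zelati, Elgindi and Widmayer, who found the first non-trivial branches of such solutions.

The stationary states form two sheets. One consists of the shear flows. The other consists of symmetric cat's eye flows with four stagnation points, together with their shear limits, and we parametrize it by a ball in an explicit subspace of the kernel of the linearized operator. We deduce necessary and sufficient conditions, in H\"older, smooth and analytic regularity, for a neutral direction to be tangent to a branch of stationary states. We also identify the shear flows along which the two sheets meet.

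The condition $r>3$ is optimal: the classification fails in every $C^3$ neighborhood of the Kolmogorov flow, even among analytic solutions.
\end{abstract}

\setcounter{tocdepth}{2}
{\small\tableofcontents}

\section{Introduction}
The long time behavior of a planar ideal fluid is organized to a large extent by its equilibria. Before asking where the solutions near a given equilibrium go, one has to know which other equilibria lie next to it. We study this question for the Euler equations
\begin{equation}\label{eq:Euler}
 \de_t\Omega+U\cdot\nabla\Omega=0,\qquad U=\nabla^\perp\Psi=(-\de_y\Psi,\de_x\Psi),\qquad \Delta\Psi=\Omega,
\end{equation}
on the square torus $\T^2=(\R/2\pi\Z)^2$.

We do not require the velocity $U$ to have mean zero, so the stream function $\Psi$ is the sum of a periodic and a linear function. Throughout the paper, $C^r$ and $W^{k,\infty}$ denote the H\"older and Lipschitz spaces of such sums, in one or two variables. The norm is the usual norm of the periodic part plus the size of the linear coefficients. A reader interested only in periodic $\Psi$ may set all linear parts to zero.

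\paragraph{Stationary States.}
By a \emph{stationary state} we mean a solution $\Psi\in C^3$ of
\begin{equation}\label{eq:stat}
 \nabla^\perp\Psi\cdot\nabla\Delta\Psi=0,
\end{equation}
and we call it a \emph{shear} if $\de_x\Psi\equiv0$. Every solution of a semilinear equation $\Delta\Psi=F(\Psi)$ with $F\in C^1$ is stationary.

The local structure of the solution set of \eqref{eq:stat} is understood in several non-degenerate situations. For flows without stagnation points, Choffrut and \v{S}ver\'ak \cite{CS12} and Danielski and Shnirelman \cite{DS24} obtained local parametrizations; see also \cite{CDG21}. In other situations all nearby states are shears \cite{LZ11,HN17,GXX24,DN24}. This can depend on the topology, as Lin and Zeng \cite{LZ11} discovered for the Couette flow. Regularity also affects the relation between $\Psi$ and $\Omega$. On simply connected domains, non-radial analytic states solve a semilinear equation \cite{EHSX24}, whereas Elgindi and Huang \cite{EH26} constructed smooth Morse states that do not, including some near the cellular flow on $\T^2$. Much less is known when $\Delta-F'(\Psi)$ has a kernel. The survey \cite[Section 3.2]{E25} singles out this case as the main obstacle to a global description of the stationary states.

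\paragraph{The Kolmogorov Flow.}
The basic degenerate example is $U_K=(\sin y,0)$, with stream function $\cos y$. It has two lines of stagnation points, and $\Delta+1$ has a four-dimensional kernel. The linearization of \eqref{eq:stat} is $\Lin_K=\sin y\,\de_x(\Delta+1)$, and its kernel consists of the functions
\begin{equation}\label{eq:xi}
 \xi=\phi(y)+a\cos(x-x_*),\qquad a\geq0,\quad x_*\in\T.
\end{equation}
Away from this kernel the linearized dynamics exhibit inviscid damping \cite{WZZ20}. Nevertheless, Coti Zelati, Elgindi and Widmayer \cite[Theorem 1]{CZEW} constructed analytic stationary states
\begin{equation}\label{eq:CZEW}
 \Psi_\eps=\cos y+\eps\Big(\cos x+\frac{\cos3y}{384}-\frac{\cos5y}{1920}\Big)+O(\eps^2)
\end{equation}
which do not lie in $\ker\Lin_K$. Thus the nonlinear damping known near the Couette flow \cite{BM15} has no analogue here. They also proved that no branch leaves in the directions $\cos x+\sin\ell y$, $\ell\geq2$. In \cite[Section 1.2]{CZEW} they posed the problems of characterizing all branches, and the full set of stationary states, near the Kolmogorov flow. We solve both.

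\subsection{Main Results}
To $\xi$ as in \eqref{eq:xi} we associate the function $G=\phi''+\phi$. For non-integer $r>3$, let $\E^r$ be the linear space of those $\xi\in\ker\Lin_K\cap C^r$ for which
\begin{align}
 &G^{(k)}(0)=G^{(k)}(\pi)=0\quad\text{for all odd }k<r-2,\tag{E1}\label{E1}\\
 &\int_0^{2\pi}\frac{G'(y)}{\sin y}\,dy=0.\tag{E2}\label{E2}
\end{align}
The integral converges because of \eqref{E1} with $k=1$. Let $\E^\infty=\bigcap_r\E^r$, and let $\E^\omega$ be the space of analytic elements of $\E^\infty$. For these $G$ is even. Since the mean of $\sin ny/\sin y$ is $1$ for odd $n$ and $0$ for even $n$, the space $\E^\omega$ consists of the analytic functions
\begin{equation}\label{eq:Eomega}
 \xi=a\cos(x-x_*)+b\sin y+\sum_{n\geq0}\phi_n\cos ny\qquad\text{with}\qquad\sum_{n\text{ odd}}n(n^2-1)\phi_n=0.
\end{equation}

\begin{theorem}[Classification near Kolmogorov]\label{thm:class}
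Let $r>3$, $r\notin\N$. There exist $\eps_0,\eps_1>0$ and a map $\Phi$ from the ball $B=\{\xi\in\E^r:\norm{\xi}_{C^r}\leq\eps_1\}$ to the stationary states of class $C^r$ with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
 \item Every stationary state with $\norm{\Psi-\cos y}_{C^r}<\eps_0$ is a shear or belongs to $\Phi(B)$.
 \item $\Phi$ is injective, and $\norm{\Phi(\xi)-\cos y}_{C^r}\simeq\norm{\xi}_{C^r}$. For every $0\leq r'<r$ it is a homeomorphism onto its image in the $C^{r'}$ topology, and
 \begin{equation}\label{eq:tangent}
  \norm{\Phi(\xi)-\cos y-\xi}_{C^{r'}}=o(\norm{\xi}_{C^r})\qquad\text{as }\norm{\xi}_{C^r}\to0.
 \end{equation}
 \item If $a=0$, then $\Phi(\xi)$ is a shear. If $a>0$, then $\Phi(\xi)$ is even about the line $x=x_*$ and strictly decreasing in $x\in(x_*,x_*+\pi)$, and the flow has exactly four stagnation points in $\T^2$: two centers and two saddles, all non-degenerate. In this case $\Phi(\xi)\notin\ker\Lin_K$ unless $G$ is constant.
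 \item Let $a>0$, and let $r'$ be a non-integer larger than $r$, or $\infty$, or $\omega$. Then $\Phi(\xi)\in C^{r'}$ if and only if $\xi\in\E^{r'}$. Moreover, the following are equivalent: $G$ is even; $\Phi(\xi)$ is even about a horizontal line; $\Phi(\xi)$ is periodic and solves $\Delta\Psi=F(\Psi)$ for some function $F$.
\end{enumerate}
\end{theorem}

Part (a) assumes no symmetry, no semilinear equation and nothing about the streamlines.

\begin{proof}[About the proof of Theorem \ref{thm:class} (details in Section \ref{sec:class})]
We first show that the vertical velocity of a nearby stationary state is a first harmonic in $x$, up to an error that is small in $C^1$ \emph{relative to its own amplitude} $a$. As in the rigidity argument of \cite{LZ11}, this comes from dividing \eqref{eq:stat} by the horizontal velocity. It follows that a non-shear state consists of two eyes of width about $\sqrt a$, separated by two jets. The vorticity is a function on the graph of streamlines (compare \cite{IK17}), and it may depend differently on $\Psi$ in the two jets. We encode it by a profile in a Banach space that does not depend on the size of the eyes.

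We then recover $\Psi$ from $a$ and the profile by a contraction argument. From \cite{CZEW} we take the idea of adjusting finitely many coefficients of the nonlinearity in order to meet the solvability conditions of $\Delta+1$. The main difficulty is that one of these conditions has to be divided by $a$, while the nonlinearity need not be Lipschitz. We overcome it by showing that every variation of $\Psi$ acts on the nonlinearity as a vertical displacement, up to an error of order $a$ (Lemma \ref{lem:lip}).
\end{proof}

Every shear direction is trivially tangent to a branch of stationary states. The next result finds all the others, and shows that the tangent cone at the Kolmogorov flow is the union of two linear spaces.

\begin{theorem}[All branches]\label{thm:branch}
Let $r>3$, $r\notin\N$, and let $\xi\in C^0$ be a function that depends on $x$. Then $\xi\in\E^r$ if and only if there are stationary states $\Psi_n$ and numbers $\eps_n\downarrow0$ such that $(\Psi_n-\cos y)/\eps_n$ is bounded in $C^r$ and converges to $\xi$ in $C^0$.

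If $\xi\in\E^\infty$, then $\Phi(\eps\xi)=\cos y+\eps\xi+o(\eps)$ in $C^\infty$. If $\xi\in\E^\omega$, then for small $\eps\geq0$
\[
 \Phi(\eps\xi)=\cos y+\eps\xi+\sum_{n\geq2}\eps^n\psi_n,
\]
where the $\psi_n$ are holomorphic, and the series converges uniformly, on a fixed complex neighborhood of $\T^2$.
\end{theorem}

\begin{remark}
\begin{enumerate}
 \item The direction in \eqref{eq:CZEW} satisfies \eqref{eq:Eomega}, since $24/384=120/1920$. The directions excluded in \cite{CZEW} violate \eqref{E1} for $k=1$. As a further example, $\cos x+\cos ny$ with $n\geq2$ is tangent to a branch if and only if $n$ is even.
 \item Condition \eqref{E2} and the case $k=1$ of \eqref{E1} express solvability at second order in $\eps$. A remark in \cite[Section 2.4]{CZEW} anticipates that this is necessary and not sufficient. The further conditions depend on the topology. For instance, a direction with $a>0$ and $G=2\sin2y-\sin4y$ is tangent to a branch, in the sense of Theorem \ref{thm:branch}, for $3<r<5$ but not for $r>5$.
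 \item By Theorem \ref{thm:class}(d), every analytic non-shear state near $\cos y$ has mean zero velocity, has two axes of symmetry, and solves a semilinear equation. Smooth states are more flexible. If $\phi\not\equiv0$ is smooth, odd and locally constant near $\pi\Z$, then $\cos x+\phi\in\E^\infty$ and $G$ is not even. For periodic $\phi$ we get smooth branches that solve no semilinear equation, like those found near the cellular flow in \cite{EH26}. If $\phi$ has a linear part, a Galilean transformation turns the branch into slow traveling waves. Slow traveling waves near non-shear first eigenfunctions were constructed in \cite{TW26}.
\end{enumerate}
\end{remark}

The intersection of $\Phi(B)$ with the shears can be described without reference to $\Phi$.

\begin{theorem}[Rigid and flexible shears]\label{thm:shear}
Let $r$ and $\eps_0$ be as in Theorem \ref{thm:class}. A shear $\Psi(y)$ with $\norm{\Psi-\cos y}_{C^r}<\eps_0$ belongs to $\Phi(B)$ if and only if
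\begin{enumerate}[label=\textup{(\roman*)}]
 \item all derivatives of $\Psi$ of odd order less than $r$ vanish at the critical points of $\Psi$, and
 \item the lowest eigenvalue of $-\de_y^2+\Psi'''/\Psi'$ on $\T$ equals $-1$.
\end{enumerate}
If these conditions hold, then $\Psi$ is the limit in $C^{r'}$, for all $r'<r$, of a $C^r$-bounded sequence of non-shear stationary states. Otherwise all stationary states in a $C^r$ neighborhood of $\Psi$ are shears.
\end{theorem}

Finally, the range $r>3$ cannot be enlarged.

\begin{theorem}[Flexibility in $C^3$]\label{thm:sharp}
For every integer $k\geq2$ and every $\eps>0$ there is an analytic, non-shear stationary state that is $2\pi/k$-periodic in $x$ and satisfies $\norm{\Psi-\cos y}_{C^3}<\eps$.
\end{theorem}

By Theorem \ref{thm:class}(c), these states lie on neither sheet.

\begin{proof}[About the proof of Theorem \ref{thm:sharp} (details in Section \ref{sec:sharp})]
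We follow the strategy of \cite{LZ11}: modify the shear near its stagnation lines until a neutral mode appears, and then bifurcate. A perturbation that is small in $C^3$ suffices because $\int dy/\abs{\sin y}$ diverges.
\end{proof}

\subsection{Perspectives}
\paragraph{Sobolev neighborhoods.}
By embedding, Theorem \ref{thm:class} covers all stationary states close to $\cos y$ in $H^s$ with $s>4$. The analogy with \cite{LZ11} suggests that their geometric description persists for $s>7/2$. We do not treat this range.

\paragraph{Other degenerate states.}
Our argument uses that each stagnation line opens into a single eye. On tori with integer aspect ratio $N\geq2$ there are $N$ eyes on each line, and they could carry different profiles. For the flows $\cos ny$ the kernel of $\Delta+n^2$ can also contain oblique modes. It would be interesting to describe the stationary states in these cases.

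\subsection{Plan of the Article}
Section \ref{sec:class} contains the proof of Theorem \ref{thm:class}. The geometric setup is in Section \ref{ssec:setup}, the rigidity statement in Section \ref{ssec:rigid} and the construction in Section \ref{ssec:contr}; they are combined in Section \ref{ssec:proof}. Theorems \ref{thm:branch} and \ref{thm:shear} are deduced in Section \ref{sec:branch}. Section \ref{sec:sharp} proves Theorem \ref{thm:sharp} and can be read independently.

\section{Classification of the Stationary States}\label{sec:class}
In terms of $h=(\Delta+1)\Psi$, equation \eqref{eq:stat} reads
\begin{equation}\label{eq:h}
 \Psi_yh_x=\Psi_xh_y.
\end{equation}
To see where $\E^r$ comes from, insert a formal series $\Psi=\cos y+\eps(\phi(y)+\cos x)+\eps^2\psi_2+\dots$. At order $\eps^2$ one finds
\[
 (\Delta+1)\de_x\psi_2=\frac{G'(y)}{\sin y}\sin x.
\]
The right-hand side is integrable only if $G'(0)=G'(\pi)=0$, and its orthogonality to $\sin x$ is \eqref{E2}. The remaining conditions in \eqref{E1} arise because the vorticity takes the same value on the upper and lower halves of a closed streamline. We therefore begin with the geometry of the streamlines.

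From now on $r>3$ is a fixed non-integer and $\alpha=\min\{r-3,\frac12\}$. Implicit constants may depend on $r$, but never on the amplitude $a$. We write $\bar f$ for the average of $f$ in $x$.

\subsection{Setup}\label{ssec:setup}
On periodic functions, let $\Pi$ be the orthogonal projection onto $\spn\{\cos x,\sin x,\cos y,\sin y\}$. Let $\Res$ be the Fourier multiplier equal to $(1-\abs k^2)^{-1}$ for $\abs k\neq1$ and to $0$ for $\abs k=1$. On linear functions we set $\Pi=0$ and $\Res=\mathrm{id}$. Both operators commute with derivatives and translations, and $\Res(\Delta+1)=1-\Pi$.

\begin{lemma}\label{lem:green}
Let $\gamma_j(x)$, $j\in\Z$, be measurable functions with $\abs{\gamma_j-j\pi}\leq1$. If $f$ is periodic and $\abs{f(x,y)}\leq\max_j\abs{y-\gamma_j(x)}^{\alpha-1}$, then $\norm{\Res f}_{W^{1,\infty}}\lesssim1$.
\end{lemma}

\begin{proof}
The convolution kernel of $\Res$ and its gradient are $O((x^2+y^2)^{-1/2})$ on $[-\pi,\pi]^2$. By rearrangement and scaling,
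\[
 \int_\R(x^2+y^2)^{-1/2}\abs{y-\gamma}^{\alpha-1}dy\lesssim\abs x^{\alpha-1}
\]
uniformly in $\gamma\in\R$. The right-hand side is integrable on $[-\pi,\pi]$.
\end{proof}

\subsubsection{Eyes and Jets}
Fix a small absolute constant $\delta_0>0$. We call $\psi\in C^2$ \emph{admissible with amplitude} $a\geq0$ if it is periodic in $x$ and
\begin{equation}\label{eq:adm}
 \norm{\psi-\cos y}_{C^2}\leq\delta_0,\qquad\norm{\psi_x+a\sin x}_{C^1}\leq\delta_0a.
\end{equation}
Then $a\lesssim\delta_0$, and $a=0$ exactly when $\psi$ is a shear. We regard $\psi$ as a function on $\T\times\R$ and denote its linear part by $\mu y$.

By the first condition in \eqref{eq:adm}, the set $\{\psi_y=0\}$ is a union of $C^1$ graphs $y=\gamma_j(x)=j\pi+O(\delta_0)$, $j\in\Z$, and
\begin{equation}\label{eq:psiy}
 \abs{\psi_y}\simeq\min_j\abs{y-\gamma_j(x)}.
\end{equation}
By the second condition, $\abs{\gamma_j'}\lesssim\delta_0a$, and $m_j(x)=\psi(x,\gamma_j(x))$ satisfies $\norm{m_j'+a\sin x}_{C^1}\lesssim\delta_0a$.

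Suppose $a>0$. Then each $m_j$, and each $\psi(\cdot,y)$, has exactly two critical points: a non-degenerate maximum near $x=0$ and a non-degenerate minimum near $x=\pi$. On the $j$-th graph $\det\nabla^2\psi=\psi_{yy}m_j''$. This graph therefore carries exactly two critical points of $\psi$, an extremum $P_j=(x_j,y_j)$ and a saddle $S_j$, both non-degenerate. Define the \emph{eyes} and the \emph{jets} by
\begin{align*}
 I_j&=\{\gamma_{j-1}(x)<y<\gamma_{j+1}(x):\ (-1)^j(\psi-\psi(S_j))>0\},\\
 J_j&=\{\gamma_j(x)<y<\gamma_{j+1}(x):\ \psi\text{ lies strictly between }\psi(S_j)\text{ and }\psi(S_{j+1})\}.
\end{align*}
Their union is dense. Since $\psi$ is strictly monotone in $y$ between consecutive graphs and $m_j$ has only two critical points, each level set of $\psi$ in $I_j\setminus\{P_j\}$ is a single closed curve, and each level set in $J_j$ is a graph over $\T$.

On the horizontal line through $S_j$, the function $(-1)^j\psi$ has its strict minimum at $S_j$. This line is thus contained in $I_j\cup\{S_j\}$. Consequently $J_j$ lies in the open strip $\Sigma_j$ bounded by the horizontal lines through $S_j$ and $S_{j+1}$.

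If $a=0$, we let $P_j=S_j$ be any point of the line $y=\gamma_j$. Then $I_j=\emptyset$ and $J_j=\Sigma_j$.

We label the streamlines by an angle. Fix a smooth odd function $\chi$ with $\chi(t+\pi)=\chi(t)+\pi$ and $\chi=0$ on $[-\frac\pi4,\frac\pi4]$. There are unique $c=O(\delta_0)$ and $R=1+O(\delta_0)$ such that
\[
 \Theta(t)=c+R\cos t+\mu\chi(t)\qquad\text{satisfies}\qquad\Theta(j\pi)=\psi(P_j)\quad\text{for all }j.
\]
Note that $-\Theta'(t)/\sin t\simeq1$. Define a function $\theta$ and small numbers $\theta_j\geq0$ by
\begin{equation}\label{eq:theta}
 \psi=\Theta(\theta),\quad\theta\in[j\pi,(j+1)\pi]\quad\text{on }\Sigma_j,\qquad\qquad\psi(S_j)=\Theta(j\pi\pm\theta_j).
\end{equation}
For $\psi=\cos y$ we have $\theta=y$. In general $\abs{\theta-j\pi}<\theta_j$ in $I_j$, and across the line through $S_j$ the angle jumps from $\theta$ to $2j\pi-\theta$. The functions $\cos\theta$ and $\chi(\theta)$ do not jump. They are affine functions of $\psi$ where $\abs{\theta-j\pi}<\frac\pi4$, and are locally smooth functions of $\psi$ elsewhere. Hence they are as regular as $\psi$, with corresponding bounds, and their $x$-derivatives are $O(a)$.

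For $\abs{y-j\pi}\leq\frac\pi2$ we have $\sin^2\theta\simeq\abs{\psi-\psi(P_j)}\simeq\abs{y-\gamma_j(x)}^2+a\abs{x-x_j}^2$, where $\abs{x-x_j}$ is the distance in $\T$. Since $\abs{\gamma_j'}\lesssim\delta_0a$, this gives
\begin{equation}\label{eq:sin}
 \abs{\sin\theta}\simeq\abs{y-y_j}+\sqrt a\,\abs{x-x_j},\qquad\abs{\nabla\psi}\lesssim\abs{\sin\theta},\qquad\theta_j\simeq\sqrt a.
\end{equation}
In particular $\abs{\sin\theta}\gtrsim d(y):=\min_j\abs{y-y_j}$ everywhere.

\subsubsection{Profiles}
We call a continuous function $H(t)$ \emph{compatible} with $\psi$ if $H(j\pi+t)=H(j\pi-t)$ for $\abs t\leq\theta_j$ and all $j$. Then $H(\theta)$ is continuous. For non-integer $s>1$ let
\[
 Y^s=\{g\in C^s:\ g^{(k)}=0\text{ on }\pi\Z\text{ for all odd }k<s\}.
\]
If $a>0$, every compatible $H\in C^s$ belongs to $Y^s$.

Compatibility depends on $\psi$, and we remove this dependence by a change of variables. Fix a continuous odd function $\kappa$ that vanishes on $[0,1]$, is smooth with $\kappa'>0$ on $[1,\infty)$, and equals $t$ for $t\geq2$. Split $g(j\pi+t)=g_j^e(t)+g_j^o(t)$ into its even and odd parts, and set
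\begin{equation}\label{eq:T}
 (Tg)(j\pi+t)=g_j^e(t)+g_j^o\big(\theta_j\kappa(t/\theta_j)\big),\qquad\abs t\leq\tfrac\pi2.
\end{equation}
If $a=0$ we set $Tg=g$. An even $g\in C^s$ is periodic and even about every $j\pi$, so $Tg=g$ in that case too.

\begin{lemma}\label{lem:profile}
Let $\psi$ be admissible and let $s>1$, $s\notin\N$.
\begin{enumerate}[label=\textup{(\roman*)}]
 \item $T$ maps $Y^s$ bijectively onto the compatible elements of $Y^s$, and $\norm{Tg}_{C^s}\simeq\norm g_{C^s}$.
 \item If $H\in Y^s$ is compatible and $\psi\in C^m$ for an integer $m>s$, then $\norm{H(\theta)}_{C^s}\lesssim\norm H_{C^s}$.
 \item Let $\psi\in C^{s+2}$, and let $h\in C^s$ be periodic in $x$ with $\nabla^\perp\psi\cdot\nabla h=0$. Then $h=H(\theta)$ for a unique compatible $H$, and $\norm H_{C^s}\lesssim\norm h_{C^s}$.
\end{enumerate}
The constants depend only on $s$ and, in \textup{(ii)} and \textup{(iii)}, on a bound for the stated norm of $\psi$.
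\end{lemma}

\begin{proof}
(i) Assume $a>0$. Call a function flat at a point if its derivatives of order less than $s$ vanish there. Then $g\in Y^s$ means that each $g_j^o$ is flat at $0$. On an interval of length at most $3$, the $C^s$ norm of a function that is flat at an endpoint is uniformly equivalent to its top order H\"older seminorm. The map $f\mapsto f\circ\kappa$ is an isomorphism from the functions in $C^s[0,3]$ that are flat at $0$ onto those that vanish on $[0,1]$. It therefore preserves the top order seminorm up to a constant. This property is invariant under dilations, so it holds for $f\mapsto f(\theta_j\kappa(\cdot/\theta_j))$ on $[0,3\theta_j]$ with the same constant. For $\abs t\geq2\theta_j$, formula \eqref{eq:T} leaves $g$ unchanged, and (i) follows.

(ii) After subtracting a multiple of $\chi$ we may assume that $H$ is periodic. Suppose first that $H$ is even. Its Littlewood--Paley decomposition has the form $H(t)=\sum_{k\geq0}p_k(\cos t)$, where $p_k$ is a polynomial of degree at most $n=2^k$ and $\norm{p_k}_{L^\infty[-1,1]}\lesssim n^{-s}\norm H_{C^s}$. The Markov and Bernstein inequalities \cite[Chapter 5]{BE95} give
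\[
 \abs{p_k^{(i)}(\cos\theta)}\leq C_i\min\Big\{n^2,\frac n{\abs{\sin\theta}}\Big\}^i\norm{p_k}_{L^\infty[-1,1]}.
\]
A derivative of $p_k(\cos\theta)$ of order $l\leq m$ is a sum of terms $p_k^{(i)}(\cos\theta)\,\de^{\beta_1}\cos\theta\cdots\de^{\beta_i}\cos\theta$ with $\abs{\beta_1}+\dots+\abs{\beta_i}=l$. By \eqref{eq:sin}, $\abs{\nabla\cos\theta}\lesssim\abs{\sin\theta}$. So a factor with $\abs\beta=1$ costs $O(n)$, and a factor with $\abs\beta\geq2$ costs $O(n^2)=O(n^{\abs\beta})$. Hence
\[
 \norm{p_k(\cos\theta)}_{C^l}\lesssim2^{k(l-s)}\norm H_{C^s},\qquad0\leq l\leq m.
\]
Since $s<m$ is not an integer, the usual dyadic summation gives the bound in $C^s$.

If $H$ is odd, it is flat on $\pi\Z$. Then $\widetilde H(t)=\operatorname{sgn}(\sin t)H(t)$ is even, with comparable $C^s$ norm, and $H(\theta)=(-1)^j\widetilde H(\theta)$ on $\Sigma_j$. The $C^s$ function $\widetilde H(\theta)$ is flat on the lines separating the strips. Indeed, for $a>0$ it vanishes in the eyes, whose closures contain these lines, and for $a=0$ it is $O(d(y)^s)$. The changes of sign therefore preserve the $C^s$ bound.

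(iii) On the segment $x=x_j$, $\abs{y-j\pi}\leq\frac{3\pi}4$, Taylor's formula gives $1-\cos(\theta-j\pi)=(y-y_j)^2q(y)$ with $q\in C^s$ and $q\simeq1$. Put
\begin{equation}\label{eq:vartheta}
 \vartheta_j(y)=j\pi+2\arcsin\big((y-y_j)\sqrt{q(y)/2}\big).
\end{equation}
Then $\vartheta_j$ equals $\theta$ outside the eye, and equals $\theta$ or $2j\pi-\theta$ inside. Also $\vartheta_j'=\psi_y/\Theta'(\vartheta_j)\simeq1$. So $\vartheta_j$ is a $C^s$ diffeomorphism with uniform bounds, and its range contains $\{\abs{t-j\pi}\leq\frac{2\pi}3\}$. On this interval the only possible definition of $H$ is $H(\vartheta_j(y))=h(x_j,y)$, and it obeys the stated bound.

The level sets of $\psi$ in each jet and each eye are connected, and $h$ is constant on them. Hence the definitions for consecutive $j$ agree, $H$ is compatible, and $h=H(\theta)$ in the eyes and jets. By continuity the identity holds everywhere.
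\end{proof}

\subsection{Rigidity}\label{ssec:rigid}
We now show that nearby stationary states are admissible and symmetric.

\begin{proposition}\label{prop:rigid}
Let $\Psi$ be a stationary state with $\eps=\norm{\Psi-\cos y}_{C^r}$ sufficiently small. Then
\[
 \Psi(x,y)=\varrho\,\psi(x-x_*,y-y_*),\qquad\abs{\varrho-1}+\abs{y_*}\lesssim\eps,
\]
where $\psi$ is periodic and even in $x$ and satisfies, for some $0\leq a\lesssim\eps$,
\begin{equation}\label{eq:rigid}
 \Pi\psi=\cos y+a\cos x,\qquad\norm{\psi-\cos y}_{C^r}\lesssim\eps,\qquad\norm{\psi_x+a\sin x}_{C^1}\lesssim\eps a.
\end{equation}
\end{proposition}

\begin{proof}
The vorticity $-\cos y+O(\eps)$ is constant along the trajectory in $\R^2$ through $(0,\frac\pi2)$. This trajectory therefore stays in $\abs{y-\frac\pi2}\lesssim\eps$, and $x\to\infty$ along it. Since $\Psi$ is constant along it as well, the linear part of $\Psi$ does not contain $x$. A translation and a scaling now give the first two properties in \eqref{eq:rigid}.

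Let $v=\psi_x$ and $h=(\Delta+1)\psi$, so that $\norm h_{C^{1+\alpha}}\lesssim\eps$. The function $vh_y$ has $C^\alpha$ norm $O(\eps\norm v_{C^1})$, and by \eqref{eq:h} it vanishes on the graphs $y=\gamma_j(x)$. Dividing \eqref{eq:h} by $\psi_y$ and using \eqref{eq:psiy}, we obtain
\[
 \abs{(\Delta+1)v}=\abs{h_x}\lesssim\eps\norm v_{C^1}\max_j\abs{y-\gamma_j(x)}^{\alpha-1}.
\]
Since $\Pi v=-a\sin x$, Lemma \ref{lem:green} yields
\[
 \norm{v+a\sin x}_{C^1}\lesssim\eps\norm v_{C^1}\lesssim\eps\norm{v+a\sin x}_{C^1}+\eps a.
\]
This proves the last bound in \eqref{eq:rigid}. In particular $\psi$ is admissible.

It remains to prove evenness when $a>0$. By Lemma \ref{lem:profile}(iii), $h=H(\theta)$ with $H\in Y^{1+\alpha}$ of norm $O(\eps)$, so that $\abs{H'(t)/\Theta'(t)}\lesssim\eps\abs{\sin t}^{\alpha-1}$. The points $(x,y)$ and $(-x,y)$ lie in the same strip $\Sigma_j$. As $\abs{\sin t}$ is concave on $[j\pi,(j+1)\pi]$, we have $\abs{\sin t}\gtrsim d(y)$ for all $t$ between $\theta(x,y)$ and $\theta(-x,y)$. Thus $f(x,y)=\psi(x,y)-\psi(-x,y)$ satisfies
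\[
 \abs{(\Delta+1)f}=\abs{h(x,y)-h(-x,y)}\lesssim\eps\,d(y)^{\alpha-1}\abs f.
\]
Since $f$ is periodic and $\Pi f=0$, Lemma \ref{lem:green} gives $\norm f_{L^\infty}\lesssim\eps\norm f_{L^\infty}$. Hence $f=0$.
\end{proof}

\subsection{Contraction Argument}\label{ssec:contr}
Guided by Proposition \ref{prop:rigid}, we look for solutions of the form
\begin{equation}\label{eq:ansatz}
 \psi=\cos y+u(y)+a\big(\cos x+w(x,y)\big).
\end{equation}
Let $0\leq a\leq\delta$, where $\delta\ll\delta_0$ will be fixed below. Let $X_a$ be the set of pairs $(u,w)$ such that $w$ is periodic and even in $x$, $\bar w=0$, $\Pi u=\Pi w=0$, and
\[
 \norm u_{W^{3,\infty}}\leq\delta,\qquad\norm{w_x}_{W^{1,\infty}}\leq\delta,\qquad\norm{aw}_{C^{5/2}}\leq\delta.
\]
This set is convex, and it is compact for the distance
\begin{equation}\label{eq:D}
 D=\norm{u_1-u_0}_{C^2}+\norm{w_1-w_0}_{L^\infty}.
\end{equation}
For $(u,w)\in X_a$ the function \eqref{eq:ansatz} is admissible with amplitude $a$. As $w_x$ vanishes at $x=0$ and $x=\pi$, we also have
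\begin{equation}\label{eq:mono}
 \psi_x=-a(1+O(\delta))\sin x.
\end{equation}

For $g\in Y^{1+\alpha}$ we abbreviate $\norm g=\norm g_{C^{1+\alpha}}$. With $\theta$, $\Theta$ and $T$ determined by $\psi$, we define $N$, $V$ and $M$ by
\begin{equation}\label{eq:NVM}
 N=(Tg)(\theta),\qquad V=\frac{(Tg)'(\theta)}{\Theta'(\theta)},\qquad M_x=V\,\de_x(\cos x+w),\quad\bar M=0.
\end{equation}
All three are linear in $g$, and $\nabla N=V\nabla\psi$ away from the critical points of $\psi$. Thus $M=(N-\bar N)/a$ if $a>0$, while $M=V(y)(\cos x+w)$ if $a=0$. Lemma \ref{lem:profile}(i) and \eqref{eq:sin} give
\begin{equation}\label{eq:bounds}
 \abs V\lesssim\norm g\,\abs{\sin\theta}^{\alpha-1},\qquad\norm N_{W^{1,\infty}}\lesssim\norm g,\qquad\abs M+\abs{M_x}\lesssim\norm g\,d(y)^{\alpha-1}.
\end{equation}
We will solve the system
\begin{equation}\label{eq:system}
 u''+u=\bar N,\qquad(\Delta+1)w=M.
\end{equation}
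It implies $(\Delta+1)\psi=N$, and for $a>0$ it is equivalent to this equation.

\begin{lemma}\label{lem:cont}
Let $a_n\to a$, let $(u_n,w_n)\in X_{a_n}$ converge to $(u,w)$ in $C^0$, and let $g_n$ be bounded in $Y^{1+\alpha}$ and converge to $g$ in $C^0$. Then $N_n\to N$ in $C^0$ and $M_n\to M$ in $L^1(\T^2)$.
\end{lemma}

\begin{proof}
By compactness, $(u,w)\in X_a$, $\psi_n\to\psi$ in $C^2$, and $\de_xw_n\to\de_xw$ uniformly. Therefore the strips and the numbers $c,R,\mu,\theta_j$ converge, and the angle $\theta$ converges almost everywhere. By \eqref{eq:T}, $T_ng_n\to Tg$ in $C^0$. This sequence is bounded in $C^{1+\alpha}$, so it converges in $C^1$. Hence $N_n\to N$ and $V_n\to V$ almost everywhere. By \eqref{eq:bounds}, the $N_n$ are uniformly Lipschitz and the $V_n$ are bounded in $L^q$ for some $q>1$. Both claims follow.
\end{proof}

The next estimate is the key step. Since $V$ may be unbounded, $M$ does not depend on $\psi$ in a Lipschitz way pointwise. After applying $\Res$ it does, uniformly in $a$.

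\begin{lemma}\label{lem:lip}
Let $(u_0,w_0),(u_1,w_1)\in X_a$ be at distance $D$, let $g\in Y^{1+\alpha}$, and let $N_i,M_i$ be the corresponding functions \eqref{eq:NVM}. Then
\[
 \norm{\bar N_1-\bar N_0}_{L^\infty}+\norm{\Res(M_1-M_0)}_{L^\infty}+\norm{\Pi(M_1-M_0)}_{L^\infty}\lesssim\norm g\,D.
\]
\end{lemma}

\begin{proof}
We normalize $\norm g=1$ and first assume $a>0$. Join the two pairs by a segment in $X_a$ with parameter $\tau\in[0,1]$, and denote $\de_\tau$ by a dot. It suffices to bound the $\tau$-derivatives of the three quantities by $CD$.

The critical points of $\psi$ are non-degenerate, so they are $C^1$ in $\tau$, and so are $c,R,\mu,\theta_j$. Consider the periodic function
\[
 \zeta=\dot\psi-\dot c-\dot R\cos\theta-\dot\mu\,\chi(\theta).
\]
Differentiating \eqref{eq:theta} and the identity $\psi(P_j)=\Theta(j\pi)$, we find
\begin{equation}\label{eq:zeta}
 \zeta=\Theta'(\theta)\,\dot\theta,\qquad\zeta(S_j)=\Theta'(j\pi+\theta_j)\,\dot\theta_j,\qquad\zeta(P_j)=0.
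\end{equation}

\emph{Step 1: $\zeta$ is a vertical displacement up to $O(aD)$.} We have $\dot\psi=\dot u+a\dot w$ and $\abs{\dot\mu}\leq D$, so the last identity in \eqref{eq:zeta} gives $\abs{\dot c}+\abs{\dot R}\lesssim D$. The functions $\cos\theta$ and $\chi(\theta)$ are bounded in $C^2$ and have $x$-derivatives $O(a)$. Hence
\[
 \norm{\bar\zeta}_{C^2}\lesssim D,\qquad\abs{\zeta-\bar\zeta}\lesssim aD.
\]
Since $\psi_y=\bar\psi'+O(a)$, the critical points of $\bar\psi$ are $\bar y_j=y_j+O(a)$. From $\zeta(P_j)=0$ we get $\bar\zeta(\bar y_j)=O(aD)$. Choose $c_1,c_2=O(aD)$ so that $\bar\zeta-c_1-c_2\cos y$ vanishes at $\bar y_0$ and $\bar y_1$, and set
\[
 \eta(y)=\frac{\bar\zeta-c_1-c_2\cos y}{\bar\psi'}.
\]
The numerator and denominator have $W^{2,\infty}$ norms $O(D)$ and $O(1)$, and the zeros $\bar y_j$ of the denominator are uniformly simple. Therefore
\begin{equation}\label{eq:eta}
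 \zeta=\eta\,\psi_y+O(aD),\qquad\norm\eta_{W^{1,\infty}}\lesssim D.
\end{equation}

\emph{Step 2: the variation of $N$.} By \eqref{eq:eta}, $\zeta(S_j)=O(aD)$. Then \eqref{eq:zeta} and $\theta_j\simeq\sqrt a$ give $\abs{\dot\theta_j}\lesssim\sqrt a\,D$. Since $(g_j^o)'(0)=0$, the function \eqref{eq:T} is $C^1$ in $(t,\theta_j)$. With $\sigma=t/\theta_j$,
\[
 \de_\tau(Tg)(j\pi+t)=(g_j^o)'\big(\theta_j\kappa(\sigma)\big)\,\big(\kappa(\sigma)-\sigma\kappa'(\sigma)\big)\,\dot\theta_j.
\]
This vanishes unless $1\leq\abs\sigma\leq2$, and there it is $O(\theta_j^\alpha\sqrt a\,D)=O(aD\abs{\sin t}^{\alpha-1})$.

By \eqref{eq:mono}, a point with $x\neq0,\pi$ is never critical. It can pass from one strip to the next only inside an eye, where $Tg$ does not see the jump of $\theta$. So $N$ is $C^1$ in $\tau$ at such a point, and $\dot N=V\zeta+(\de_\tau Tg)(\theta)$. Using \eqref{eq:eta}, $V\psi_y=N_y$ and \eqref{eq:bounds}, we arrive at
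\begin{equation}\label{eq:Ndot}
 \dot N=\eta\,N_y+aE,\qquad\abs E\lesssim D\,\abs{\sin\theta}^{\alpha-1}.
\end{equation}

\emph{Step 3: averaging.} By \eqref{eq:sin}, $\abs{\bar E}\lesssim D\int_{-\pi}^\pi(\sqrt a\,\abs x)^{\alpha-1}dx\lesssim Da^{(\alpha-1)/2}$. Hence $\de_\tau\bar N=\eta\bar N'+a\bar E=O(D)$. Subtracting this identity from \eqref{eq:Ndot} and dividing by $a$ gives
\[
 \dot M=\eta M_y+E-\bar E=\de_y(\eta M)-\eta'M+E-\bar E.
\]
Each of $\eta M$, $\eta'M$, $E$ and $\bar E$ is $O(D\,d(y)^{\alpha-1})$. Lemma \ref{lem:green} now gives $\norm{\Res\dot M}_{L^\infty}\lesssim D$, and an integration by parts gives $\norm{\Pi\dot M}_{L^\infty}\lesssim D$. This proves the lemma for $a>0$.

If $a=0$, mollify $w_0$ and $w_1$ with the same even, non-negative kernel at scale $1/n$. This does not increase $D$, and the mollified pairs lie in $X_{a_n}$ if $a_n\downarrow0$ fast enough. The estimate passes to the limit by Lemma \ref{lem:cont}.
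\end{proof}

The solvability condition for \eqref{eq:system} is the vanishing of
\[
 \Lambda_{u,w}\,g:=\Pi(\bar N+M)\in\spn\{\cos y,\sin y,\cos x\}.
\]
Here $\Pi\bar N$ supplies the first two components and $\Pi M$ the third. If $a=0$ and $u=w=0$, then $N=g(y)$ and $M=-g'(y)\cos x/\sin y$, and $\Lambda_{u,w}$ becomes
\[
 Lg=\Pi g-\Big(\frac1{2\pi}\int_0^{2\pi}\frac{g'(t)}{\sin t}\,dt\Big)\cos x.
\]
Fix a smooth, odd, periodic function $e$ that vanishes near $\pi\Z$ and has $\Pi e=\sin y$, and put
\[
 Z=\spn\{\cos t,\cos3t,e\},\qquad Y_0^s=Y^s\cap\ker L.
\]
The operator $L$ maps the three generators of $Z$ to $\cos y+\cos x$, $3\cos x$ and $\sin y$. Hence $Y^s=Y^s_0\oplus Z$, and the $Z$-component of an even function lies in $\spn\{\cos t,\cos3t\}$. Conditions \eqref{E1} and \eqref{E2} say precisely that $G\in Y_0^{r-2}$.

By Lemma \ref{lem:cont} we can now fix $\delta$ so small that $\Lambda_{u,w}|_Z$ is invertible, with uniformly bounded inverse, for all $a\leq\delta$ and $(u,w)\in X_a$.

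\begin{proposition}\label{prop:contr}
There is $\eps_2>0$ such that for $0\leq a\leq\delta$ and $G\in Y_0^{1+\alpha}$ with $\norm G\leq\eps_2$, the system \eqref{eq:system} has exactly one solution $(u,w,g)\in X_a\times(G+Z)$. It satisfies
\begin{equation}\label{eq:small}
 \norm u_{C^2}+\norm w_{L^\infty}+\norm g\lesssim\norm G,
\end{equation}
and depends continuously on $(a,G)$ with respect to the $C^0$ norms. The function $\psi=\psi[a,G]$ given by \eqref{eq:ansatz} is a stationary state. If $G$ is even, then $g$ is even and $\psi$ is even in $y$. If $G\in Y^s$ for a non-integer $s\geq1+\alpha$, then
\begin{equation}\label{eq:higher}
 \norm{\psi-\cos y-a\cos x}_{C^{s+2}}\leq C\norm G_{C^s},
\end{equation}
where $C$ depends only on $r$, $s$ and a bound for $\norm G_{C^s}$.
\end{proposition}

\begin{proof}
For each $(u,w)\in X_a$ there is a unique $g\in G+Z$ with $\Lambda_{u,w}\,g=0$, and $\norm g\lesssim\norm G$ by \eqref{eq:bounds}. With this choice of $g$, define
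\[
 \K(u,w)=(\Res\bar N,\Res M).
\]
The solutions of \eqref{eq:system} in $X_a\times(G+Z)$ correspond exactly to the fixed points of $\K$. By \eqref{eq:bounds}, Lemma \ref{lem:green} and Schauder estimates,
\[
 \norm{\Res\bar N}_{W^{3,\infty}}+\norm{\Res M_x}_{W^{1,\infty}}+\norm{\Res(N-\bar N)}_{C^{5/2}}\lesssim\norm G.
\]
So $\K$ maps $X_a$ to itself if $\eps_2$ is small, and its fixed points obey \eqref{eq:small}.

Take two pairs at distance $D$, with associated profiles $g_0$ and $g_1$. Then $g_1-g_0\in Z$ and
\[
 \Lambda_{u_1,w_1}(g_1-g_0)=(\Lambda_{u_0,w_0}-\Lambda_{u_1,w_1})\,g_0,
\]
so $\norm{g_1-g_0}\lesssim\norm GD$ by Lemma \ref{lem:lip}. To compare the values of $\K$, we first change the pair with $g_0$ fixed, using Lemma \ref{lem:lip}. We then change $g_0$ to $g_1$, using linearity, \eqref{eq:bounds} and Lemma \ref{lem:green}. This shows that $\K$ has Lipschitz constant $O(\norm G)$ for the distance \eqref{eq:D}. It is thus a contraction if $\eps_2$ is small.

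If $(a_n,G_n)\to(a,G)$, the corresponding solutions are precompact in $C^0$. By Lemma \ref{lem:cont} every limit point solves the problem for $(a,G)$, and uniqueness gives continuity.

Next, $\psi-\cos y-a\cos x=\Res N$ and $\norm g_{C^s}\lesssim\norm G_{C^s}$. Suppose $\psi$ is bounded in $C^m$ for an integer $m\geq2$, as is the case for $m=2$. Lemma \ref{lem:profile}(i)--(ii) and Schauder estimates give $\norm{\Res N}_{C^{s'+2}}\lesssim\norm G_{C^s}$ with $s'=\min\{s,m-\frac12\}$. Iterating proves \eqref{eq:higher}. In particular $\psi\in C^{3+\alpha}$. Since $\nabla\Delta\psi=(V-1)\nabla\psi$ almost everywhere, $\psi$ is stationary.

Finally, let $G$ be even and let $(u,w)$ be even in $y$. Then $\theta$ is odd in $y$, so $N$ and $M$ are even in $y$ for every even profile. Thus $\Lambda_{u,w}$ maps even profiles into $\spn\{\cos y,\cos x\}$. By injectivity it maps $\spn\{\cos t,\cos3t\}$ onto this plane. Hence $g$ is even, and $\K$ preserves the closed set of pairs that are even in $y$. The fixed point lies in this set.
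\end{proof}

\subsection{Proof of Theorem \ref{thm:class}}\label{ssec:proof}
A small $\xi\in\E^r$ can be written as
\begin{equation}\label{eq:coords}
 \cos y+\xi=\varrho\cos(y-y_*)+a\cos(x-x_*)+\Res G,\qquad G\in Y_0^{r-2},
\end{equation}
with $\abs{\varrho-1}+\abs{y_*}+a+\norm G_{C^{r-2}}\simeq\norm\xi_{C^r}$. Conversely, all small values of these parameters define an element of $\E^r$. For $\eps_1$ small and $\xi\in B$ we set
\begin{equation}\label{eq:Phi}
 \Phi(\xi)(x,y)=\varrho\,\psi[a,G](x-x_*,y-y_*).
\end{equation}
If $a=0$, this is a shear and the choice of $x_*$ is irrelevant. By Proposition \ref{prop:contr}, $\Phi(\xi)$ is stationary and $\norm{\Phi(\xi)-\cos y}_{C^r}\lesssim\norm\xi_{C^r}$.

\paragraph{Part (a).}
Let $\Psi$ be a non-shear stationary state with $\eps=\norm{\Psi-\cos y}_{C^r}<\eps_0$, and take $\varrho,x_*,y_*,a,\psi$ from Proposition \ref{prop:rigid}. Then $a>0$. If $\eps_0$ is small, \eqref{eq:rigid} shows that $\psi$ has the form \eqref{eq:ansatz} with $(u,w)\in X_a$. By Lemma \ref{lem:profile}(iii) and (i), $(\Delta+1)\psi=(Tg)(\theta)$ for some $g\in Y^{r-2}$ of norm $O(\eps)$. So $(u,w,g)$ solves \eqref{eq:system}. Let $G$ be the component of $g$ in $Y_0^{r-2}$. The uniqueness in Proposition \ref{prop:contr} gives $\psi=\psi[a,G]$. Thus $\Psi=\Phi(\xi)$, where $\xi$ is defined by \eqref{eq:coords} and lies in $B$ if $\eps_0\ll\eps_1$.

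\paragraph{Part (b).}
The function $\Pi\Phi(\xi)=\varrho\cos(y-y_*)+\varrho a\cos(x-x_*)$ determines $\varrho$, $y_*$ and $a\cos(x-x_*)$. Hence $\Phi(\xi)$ determines $\psi$. By Lemma \ref{lem:profile}(iii) and (i), $\psi$ determines $g$, and therefore $G$, and
\[
 \norm G_{C^{r-2}}\lesssim\norm{(\Delta+1)\psi}_{C^{r-2}}\lesssim\norm{\Phi(\xi)-\cos y}_{C^r}.
\]
This proves injectivity and the equivalence of norms.

On bounded subsets of $C^r$ the topologies of all $C^{r'}$, $0\leq r'<r$, coincide. Conditions \eqref{E1} and \eqref{E2} are closed in $C^{r'}$ for $r'$ close to $r$, so $B$ is compact in this topology. By Proposition \ref{prop:contr}, $\Phi$ is continuous, and so it is a homeomorphism onto its image.

By interpolation it suffices to prove \eqref{eq:tangent} for $r'=0$. From \eqref{eq:small}, \eqref{eq:coords} and \eqref{eq:Phi},
\[
 \Phi(\xi)-\cos y-\xi=u-\Res G+O(\norm\xi_{C^r}^2)\qquad\text{in }C^0.
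\]
Let $\lambda_n=\norm{\xi_n}_{C^r}\to0$. The sequence $g_n/\lambda_n$ is bounded in $Y^{1+\alpha}$, so along a subsequence it converges in $C^0$ to some $g_*$. Lemma \ref{lem:cont} gives $u_n/\lambda_n\to\Res g_*$ and
\[
 \lim Lg_n/\lambda_n=Lg_*=\lim\Lambda_{u_n,w_n}\,g_n/\lambda_n=0.
\]
So the $Z$-component of $g_n/\lambda_n$ tends to zero, and $G_n/\lambda_n\to g_*$. Hence $(u_n-\Res G_n)/\lambda_n\to0$, which proves \eqref{eq:tangent}.

\paragraph{Part (c).}
Let $a>0$. Evenness is built into $X_a$, monotonicity is \eqref{eq:mono}, and the stagnation points of $\psi$ in $\T^2$ are $P_0,P_1,S_0,S_1$. If $\Phi(\xi)\in\ker\Lin_K$, then $V\psi_x=N_x=0$, so $V=0$ almost everywhere by \eqref{eq:mono}. Then $Tg$ is constant, and so are $g$ and $G$.

\paragraph{Part (d).}
Write $H=Tg$, so that $(\Delta+1)\psi=H(\theta)$. Let $r'>r$ be a non-integer. If $\xi\in\E^{r'}$, then $\psi\in C^{r'}$ by \eqref{eq:higher}. If $\psi\in C^{r'}$, then $g\in Y^{r'-2}$ by Lemma \ref{lem:profile}(iii) and (i), so $\xi\in\E^{r'}$. The case $r'=\infty$ follows.

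We turn to the three equivalent statements. If $G$ is even, then $\psi$ is even in $y$ by Proposition \ref{prop:contr}. If $\psi$ is even about a horizontal line, then $\mu=0$, and $\Pi\psi=\cos y+a\cos x$ is even about the same line. So $\psi$ is even in $y$, the angle $\theta$ is odd in $y$, and $H$ is even. If $H$ is even, then $g=H$, so $G$ is even. In that case $\mu=0$ and
\begin{equation}\label{eq:semi}
 \Delta\psi=-\psi+f\Big(\frac{\psi-c}R\Big),\qquad\text{where }g(t)=f(\cos t).
\end{equation}
Conversely, if $\mu=0$ and $\Delta\psi=F(\psi)$, then $H=F\circ\Theta+\Theta$ is even.

It remains to treat $r'=\omega$. If $\xi\in\E^\omega$, then $G$ and $g$ are even and analytic. So $f$ in \eqref{eq:semi} is analytic on $[-1,1]$, and $\psi$ is analytic because it is a classical solution of an analytic elliptic equation \cite{M58}.

Conversely, let $\psi$ be analytic. On $I_j\cup\Sigma_j\cup I_{j+1}$ we have $\Delta\psi=F_j(\psi)$, for a function $F_j$ on the interval with endpoints $\psi(P_j)$ and $\psi(P_{j+1})$. Every interior value is attained at a non-critical point of this open set, so $F_j$ is analytic in the open interval. Since $F_{j-1}=F_j$ on $\psi(I_j)$, we get $F_{-1}=F_0=F_1$ on $[-\frac12,\frac12]$. Periodicity of the vorticity gives $F_1(2\pi\mu)=F_{-1}(0)$. But $F_0'=\Delta\psi_y/\psi_y$ is close to $-1$ on $[-\frac12,\frac12]$, so $\mu=0$. Now $\cos\theta=(\psi-c)/R$ is analytic, and hence so are the maps \eqref{eq:vartheta} and the profile $H$. Being even near $0$, the function $H$ is even. Thus $g=H$ and $G$ are even and analytic, and $\xi\in\E^\omega$. \qed

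\section{Branches and Their Base Points}\label{sec:branch}
\subsection{Proof of Theorem \ref{thm:branch}}
If $\xi\in\E^r$, the states $\Phi(\eps_n\xi)$ have the required properties by Theorem \ref{thm:class}(b). Conversely, let $\Psi_n$ be as in the statement. Since $\xi$ depends on $x$, so does $\Psi_n$ for large $n$. By Theorem \ref{thm:class}, $\Psi_n=\Phi(\xi_n)$ with $\norm{\xi_n}_{C^r}\lesssim\eps_n$, and \eqref{eq:tangent} shows that $\xi_n/\eps_n\to\xi$ in $C^0$. Closed balls of $\E^r$ are compact in $C^0$, so $\xi\in\E^r$.

If $\xi\in\E^\infty$, then $(\Phi(\eps\xi)-\cos y)/\eps$ is bounded in every $C^k$ by \eqref{eq:higher}. It therefore converges to $\xi$ in $C^\infty$.

Now let $\xi\in\E^\omega$, with parameters $a$ and $G$. Consider the map $\K$ for the data $(\eps a,\eps G)$, acting on pairs that are even in $y$. Only linear combinations of the profiles $G$, $\cos t$ and $\cos3t$ occur. Each of these has the form $f(\cos t)$ with $f$ holomorphic near $[-1,1]$, and for it
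\[
 N=f\Big(\frac{\psi-c}R\Big),\qquad c+R=\psi(0,0),\qquad c-R=\psi(\pi,\pi).
\]
Let $\mathcal A$ be the Banach algebra of bounded holomorphic functions on $\{\abs{\operatorname{Im}x},\abs{\operatorname{Im}y}<\sigma\}$ that are periodic and even in each variable. Let $u,w$ range over the subspaces of $\mathcal A$ given by the linear constraints in $X_a$. If $\sigma$ is small, $N$ is a holomorphic $\mathcal A$-valued function of the amplitude and of $(u,w)$ near the origin. The same holds for $M$. Indeed, $N-\bar N$ vanishes at amplitude zero, where its derivative in the amplitude is $V(\cos x+w)$.

The operators $\Pi$ and $\Res$ are bounded on $\mathcal A$. So $\K$ extends to a holomorphic function of $(\eps,u,w)$ near the origin, and it vanishes identically for $\eps=0$. The implicit function theorem gives a fixed point $(u,w)=O(\eps)$ that is holomorphic in $\eps$ and real for real $\eps$. For small $\eps\geq0$ it lies in $X_{\eps a}$, so it is the solution from Proposition \ref{prop:contr}. The parameters $\varrho$ and $y_*$ in \eqref{eq:Phi} are analytic in $\eps$ as well. After decreasing $\sigma$ we obtain a convergent power series for $\Phi(\eps\xi)$, whose linear term is $\eps\xi$ by \eqref{eq:tangent}. \qed

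\subsection{Proof of Theorem \ref{thm:shear}}
Conditions (i) and (ii) are invariant under translation and scaling. We may therefore replace $\Psi$ by $\psi=\cos y+u$ with $\Pi u=0$ and $\norm u_{C^r}\lesssim\eps_0$. By Lemma \ref{lem:profile}(iii), $\theta$ is a $C^{r-2}$ diffeomorphism of $\R$, and $\psi''+\psi=g(\theta)$ with $\norm g_{C^{r-2}}\lesssim\eps_0$. By Proposition \ref{prop:contr}, $\Psi\in\Phi(B)$ if and only if $g\in Y^{r-2}$ and there is $w$ with $(u,w)\in X_0$ and
\begin{equation}\label{eq:mode}
 (\Delta+1)w=V(\cos x+w),\qquad V=1+\psi'''/\psi'.
\end{equation}

We first show that $g\in Y^{r-2}$ is equivalent to (i). Place the origins of $y$ and $\theta$ at a critical point of $\psi$, and let $\psi^o$ and $g^o$ be the odd parts of $\psi$ and $g$. Near the origin $\psi$ is an affine function of $\cos\theta$, and $\theta(y)/y\simeq1$. Hence $\abs{\theta(y)+\theta(-y)}\lesssim\abs{\psi^o(y)/y}$. Taking the odd part of $\psi''+\psi=g(\theta)$, we get
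\[
 g^o(\theta(y))=(\psi^o)''(y)+O\big(\abs{\psi^o(y)/y}\big).
\]
If (i) holds at this critical point, the right-hand side is $O(\abs y^{r-2})$, so all derivatives of $g^o$ of order less than $r-2$ vanish at $0$. If (i) fails there, then $\psi^o\sim by^k$ with $b\neq0$ and $3\leq k<r$. In that case $\abs{g^o(t)}\simeq\abs t^{k-2}$, and $g\notin Y^{r-2}$.

Now assume (i), so that $\norm V_{L^1}\lesssim\eps_0$ by \eqref{eq:bounds}. The operator in (ii) is $-\de_y^2+V-1$. Thus (ii) holds if and only if $\varphi''=V\varphi$ has a positive periodic solution. If $w$ solves \eqref{eq:mode}, then
\[
 \varphi(y)=\frac1\pi\int_\T(\cos x+w)\cos x\,dx=1+O(\delta)
\]
is such a solution. Conversely, let $\varphi$ be one, normalized to have mean $1$. Then $\norm{\varphi'}_{L^\infty}\leq\norm V_{L^1}\norm\varphi_{L^\infty}$, which gives $\norm{\varphi-1}_{W^{1,\infty}}\lesssim\eps_0$. So $w=(\varphi-1)\cos x$ solves \eqref{eq:mode}, and $(u,w)\in X_0$ for $\eps_0$ small. This proves the equivalence.

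If $\Psi=\Phi(\xi)$, then $\Phi(\xi+a\cos x)\to\Psi$ in $C^{r'}$ as $a\downarrow0$, by Theorem \ref{thm:class}(b). If $\Psi\notin\Phi(B)$, then a $C^r$ neighborhood of $\Psi$ misses the closed set $\Phi(B)$, and Theorem \ref{thm:class}(a) applies. \qed

\section{Flexibility in $C^3$}\label{sec:sharp}
In this section we prove Theorem \ref{thm:sharp}. Let $\sigma>0$ be small and put $b=\abs{\log\sigma}^{-1/2}$. Let $p$ be the odd periodic solution of
\[
 p''=-\frac{b\sin y}{\sqrt{\sin^2y+\sigma^2}}.
\]
It is analytic and satisfies $p(y+\pi)=-p(y)$, $\norm p_{C^2}\lesssim b$ and $\abs p\lesssim b\abs{\sin y}$. For $\tau\in[0,1]$ let $U_\tau=\sin y+\tau p$, and let $\Psi_\tau$ be the mean zero primitive of $-U_\tau$. Then $\norm{\Psi_\tau-\cos y}_{C^3}\lesssim b$, which is less than $\eps/2$ for small $\sigma$.

Both $\Psi_\tau$ and $\Psi_\tau''$ are even and analytic, so they are analytic functions of $\cos y\in[-1,1]$. The derivative of $\Psi_\tau$ with respect to $\cos y$ is $U_\tau/\sin y=1+O(b)$. Hence $\Psi_\tau''=F_\tau(\Psi_\tau)$, where $F_\tau$ is analytic near the range of $\Psi_\tau$ and depends analytically on $\tau$. The potential $Q_\tau=F_\tau'(\Psi_\tau)=U_\tau''/U_\tau$ is even and $\pi$-periodic, and
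\begin{equation}\label{eq:Q}
 Q_\tau+1=\tau\,\frac{p''+p}{U_\tau}\leq\tau b\Big(C-\frac1{2\sqrt{\sin^2y+\sigma^2}}\Big).
\end{equation}

Let $\lambda_0(\tau)<\lambda_1(\tau)<\dots$ be the eigenvalues of $-\de_y^2+Q_\tau$ on even periodic functions, that is, the Neumann eigenvalues on $(0,\pi)$. They are simple and analytic in $\tau$. We claim that for small $\sigma$,
\begin{equation}\label{eq:eigs}
 \lambda_0(0)=-1,\qquad\lambda_0(1)<-k^2,\qquad\lambda_1(\tau)<0<\lambda_2(\tau)\quad\text{for }0<\tau\leq1.
\end{equation}
The first identity holds because $Q_0=-1$. By \eqref{eq:Q}, the form $\int_\T(f')^2+Q_\tau f^2$ is at most $-c\tau b\abs{\log\sigma}=-c\tau/b$ for both $f=1$ and $f=\cos y$, with an absolute constant $c>0$. These two functions are orthogonal for the form, since $Q_\tau$ is $\pi$-periodic. This gives the bounds on $\lambda_0(1)$ and $\lambda_1$. Next, $U_\tau$ is a positive Dirichlet eigenfunction on $(0,\pi)$ with eigenvalue $0$. The eigenfunction for $\lambda_2$ has two zeros in $(0,\pi)$, so it is a Dirichlet eigenfunction on a strictly smaller interval. Hence $\lambda_2>0$, and \eqref{eq:eigs} is proved.

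By analyticity, $\lambda_0(\tau)+k^2$ changes sign at an isolated zero $\tau_*\in(0,1)$. We work with periodic $C^{7/2}$ functions that are even in $x$ and in $y$ and have period $2\pi/k$ in $x$. On them, $-\Delta+Q_\tau$ has the eigenvalues $\lambda_n(\tau)+j^2k^2$ with $n,j\geq0$. By \eqref{eq:eigs}, only the one with $(n,j)=(0,1)$ vanishes at $\tau_*$. Denote its normalized eigenfunction by $e_\tau=\varphi_\tau(y)\cos kx$.

We look for a solution of $-\Delta\Psi+F_\tau(\Psi)=0$ of the form
\[
 \Psi=\Psi_\tau+Ae_\tau+\rho,\qquad\rho\perp e_\tau.
\]
For $(\tau,A)$ near $(\tau_*,0)$, the implicit function theorem solves the component of the equation orthogonal to $e_\tau$, with $\rho=O(A^2)$ in $C^{7/2}$. The remaining component is a continuous scalar equation of the form
\[
 (\lambda_0(\tau)+k^2)A+O(A^2)=0.
\]
For each small $A\neq0$ it has a solution $\tau$ near $\tau_*$, by the intermediate value theorem. The resulting $\Psi$ is stationary, and it is analytic by \cite{M58}. It is not a shear because $A\neq0$, and it satisfies $\norm{\Psi-\cos y}_{C^3}<\eps$ if $A$ is small. \qed

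\end{document}
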